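\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Pf}{\noindent {\em Proof.} }
\newcommand{\Rk}{\noindent {\em Remark.} }
\newcommand{\qed}{\hspace*{\fill}$\Box$\medskip}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title{An Isoperimetric Upper Bound by the Average Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the isoperimetric profile of a closed Riemannian surface, or of
its universal cover, is at most $\sqrt2$ times that of the constant curvature
model with the same average curvature. No pointwise curvature bound is assumed.
\end{abstract}

\section{Introduction}

The isoperimetric profile of a surface records the least length needed to
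enclose a given area. If the Gauss curvature is everywhere at least $\kappa$,
metric balls show that the profile is no larger than that of the model surface
of curvature $\kappa$ (see \cite{mj}). The problem we consider is how much of
this comparison survives when only the integral of the curvature is known.

Papasoglu \cite{p} cut any Riemannian two-sphere of area $A$ into two discs of
area at least $A/4$ by a curve of length about $2\sqrt{3A}$; see also \cite{a}.
Prescribing the area exactly is harder. Balacheff and Sabourau \cite{bs}
bisected a surface of genus $\gamma$ with length $C\sqrt{(\gamma+1)A}$, using a
bound for sweepouts with $C\le 10^8$. On spheres, Liokumovich \cite{l} obtained
the bound $52\sqrt A$ for every prescribed area. Conformal classes in higher
dimensions were treated in \cite{gl}. These bounds come from repeated
subdivision. They do not depend on the prescribed area, and their constants are
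far from those of the model. Here we recover the comparison with the model, for
every area and every topological type, up to a factor $\sqrt2$.

We write $|E|$ for the volume and $P(E)$ for the perimeter of a subset $E$ of a
Riemannian manifold $N$, and
\[
I_N(v)=\inf\{P(E): |E|=v\},\qquad 0<v<|N|.
\]
For a closed surface $(M,g)$ of area $A$, the average of the Gauss curvature is
\[
\kappa=\frac{2\pi\chi(M)}{A}.
\]
The simply connected surface of constant curvature $\kappa$ has profile
\[
I_\kappa(v)=\sqrt{4\pi v-\kappa v^2}.
\]

\begin{theo}\label{main}
Let $(M,g)$ be a closed connected Riemannian surface, orientable or not. Let $N$
be a normal Riemannian covering of $M$, for instance $M$ itself or its universal
cover. Then
\[
I_N(v)\le \sqrt2\; I_\kappa(v)\qquad\mbox{for all } 0<v<|N|.
\]
\end{theo}

When $g$ has constant curvature and $N$ is the universal cover, $I_N=I_\kappa$.
So the dependence on $v$ and $\kappa$ is the correct one, and the best constant
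lies between $1$ and $\sqrt2$. We expect it to be $1$. We do not prove this, and
in that respect the theorem falls short of a sharp comparison.

\begin{coro}\label{cor}
\begin{enumerate}
\item[(a)] Every Riemannian two-sphere of area $A$ satisfies
$I(v)^2\le 8\pi v(1-v/A)$. In particular it is divided into two parts of equal
area by curves of total length at most $\sqrt{2\pi A}<2.51\sqrt A$.
\item[(b)] Every doubly periodic Riemannian metric on the plane satisfies
$I(v)^2\le 8\pi v$ for all $v>0$.
\item[(c)] If the universal cover of $M$ satisfies $I(v)^2>8\pi v$ for a single
value of $v$, then $\chi(M)<0$ and
$A\le 4\pi|\chi(M)|\,v^2/(I(v)^2-8\pi v)$.
\end{enumerate}
\end{coro}

In (a) the number $2.51$ replaces the $52$ of \cite{l}, while the equator of a
round sphere has length $\sqrt{\pi A}\approx1.77\sqrt A$. As in \cite{bs}, the
two parts need not be connected.

The method also gives a bound in every dimension. Let
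$\varphi:M^n\to S^m$ be a conformal immersion; when $n=2$ we allow finitely many
branch points. Following Li and Yau \cite{ly}, let $V_c(\varphi)$ be the
supremum of the volume of $\sigma\circ\varphi$, counted with multiplicity, over
all M\"obius transformations $\sigma$ of $S^m$.

\begin{theo}\label{conf}
If $M^n$, $n\ge2$, is closed and connected and has volume $V$, then
\[
I_M(v)^2\le n\,V_c(\varphi)^{2/n}\,V^{1-2/n}\;v\Bigl(1-\frac vV\Bigr).
\]
In particular, an orientable surface of genus $\gamma$ and area $A$ is bisected
by curves of total length at most $\sqrt{\pi(\gamma+3)A}$.
\end{theo}

Cheeger's inequality \cite{c} and the eigenvalue bound of \cite{ly} together
produce a cut whose volume is not under control. Theorem \ref{conf} prescribes
the volume, and at $v=V/2$ it also halves the resulting bound on the Cheeger
constant.

We do not minimize perimeter. Instead we maximize a logarithmic energy among
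densities of mass $v$, and show that the maximizer has a short boundary. The
proof has three ingredients: 1) the Green function of the model, transplanted to
the surface and corrected by means of the Gauss--Bonnet formula; 2) the first
variation, which bounds the Dirichlet integral of the maximizer; 3) the second
variation, which bounds the area of its transition layer.

The variational problem is a version of the classical one for steady vortex
patches \cite{t,b}. For patches in planar domains, Cao, Wang and Wang \cite{cww}
write the second variation as a weighted trace inequality and use it to study
the regularity of the boundary. Our test functions are those of Hersch \cite{h}.
They were applied to a volume constrained second variation by Christodoulou and
Yau \cite{cy}.

\section{Basic Facts on the Model Kernel}

In this section we construct the kernel and record two standard lemmas. Areas,
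gradients and integrals refer to $g$ unless another metric is indicated, and
$\Delta=\operatorname{div}\nabla$.

Let $X\to M$ be the universal cover and $\Gamma$ its group of deck
transformations. By uniformization, $g$ is conformal to a metric $g_0$ on $M$ of
constant curvature $k\in\{1,0,-1\}$. We identify $X$ with the Riemann sphere,
the plane or the unit disc, in such a way that
\[
g_0=\frac{4|dz|^2}{(1+k|z|^2)^2}.
\]
Thus $X\subset S^2$ conformally. The group $\Gamma$ acts cocompactly by
isometries of both metrics. Let $d$ and $dA_0$ be the distance and the area
element of $g_0$.

Put $s_k(r)=\sin r$, $r$, $\sinh r$ for $k=1,0,-1$, and
$\Psi(r)=-\frac1{2\pi}\log s_k(r/2)$. The model kernel is
$G_k(z,w)=\Psi(d(z,w))$. In coordinates,
\begin{equation}\label{gk}
G_k(z,w)=-\frac1{2\pi}\log|z-w|+\frac1{4\pi}\log(1+k|z|^2)
+\frac1{4\pi}\log(1+k|w|^2).
\end{equation}
Since the measure $\Delta u\,dA$ depends only on the conformal class,
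\[
-\Delta G_k(\cdot,w)\,dA=\delta_w-\frac{k}{4\pi}\,dA_0 .
\]
The last term can have any size pointwise when compared with $dA$. However, by
Gauss--Bonnet, $k\,dA_0$ and $\kappa\,dA$ have the same integral over $M$. Hence
there is $\phi\in C^\infty(M)$ with
\[
-\Delta\phi\,dA=\frac1{4\pi}\,(k\,dA_0-\kappa\,dA).
\]
We lift $\phi$ to $X$ and define
\[
G(x,y)=\Psi(d(x,y))+\phi(x)+\phi(y),\qquad
B(\eta)=\int_X\!\int_X G(x,y)\eta(x)\eta(y).
\]

\begin{lem}\label{kernel}
The kernel $G$ is symmetric and invariant under the diagonal action of $\Gamma$,
and
\begin{equation}\label{lap}
-\Delta G(\cdot,y)=\delta_y-\frac{\kappa}{4\pi}.
\end{equation}
If $\eta$ is bounded, has compact support in $X$, and $\int_X\eta=0$, then for
all $\psi\in C^\infty(S^2)$
\begin{equation}\label{dual}
\Bigl(\int_X\eta\psi\Bigr)^2\le B(\eta)\int_{S^2}|\nabla\psi|^2,
\end{equation}
where the last integral is taken in the round metric.
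\end{lem}

\Pf Only (\ref{dual}) is not immediate. By (\ref{gk}),
$G(x,y)=G_1(x,y)+a(x)+a(y)$ with $a$ continuous on $X$. As $\int\eta=0$, we may
compute $B(\eta)$ with the Green function $G_1$ of the round sphere. The measure
$\eta\,dA$ has total mass zero and bounded density on $S^2$. Its potential
$u=\int G_1(\cdot,y)\eta(y)\,dA(y)$ therefore lies in $H^1(S^2)$ and satisfies
\[
\int_{S^2}\langle\nabla u,\nabla\psi\rangle=\int_X\eta\psi,\qquad
\int_{S^2}|\nabla u|^2=B(\eta).
\]
Now apply the Cauchy--Schwarz inequality. \qed

We will use the following centering lemma of Hersch \cite{h} (see \cite{ly} for
$m>2$).

\begin{lem}\label{hersch}
For every finite Borel measure $\nu$ on $S^m\subset\mathbb{R}^{m+1}$ without
atoms there is a M\"obius transformation $\sigma$ of $S^m$ with
$\int\sigma\,d\nu=0$.
\end{lem}

The last lemma says that a small error in volume is cheap to correct. For the
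elementary properties of perimeter, including the coarea formula, we refer to
\cite{m}.

\begin{lem}\label{ball}
Let $N^n$, $n\ge2$, be a Riemannian covering of a closed manifold, and let
$0<v<|N|$. There are $C,\delta_0>0$ such that, whenever $\delta\le\delta_0$ and
$v-\delta\le|E|\le v$,
\[
I_N(v)\le P(E)+C\delta^{(n-1)/n}.
\]
\end{lem}

\Pf There is $r_0\le1$ such that all balls $B_r(x)$ with $r\le r_0$ have volume
at least $cr^n$ and perimeter at most $C'r^{n-1}$. Fix a compact set $D$ with
$|D|>v$, and let $D_1$ be its $1$-neighborhood. By Fubini's theorem,
\[
\int_{D_1}|B_r(x)\setminus E|\,dx\ge\int_{D\setminus E}|B_r(y)|\,dy
\ge cr^n(|D|-v).
\]
So there is a constant $C''$, independent of $E$ and $\delta$, such that for
$r=C''\delta^{1/n}$ some $x$ has $|B_r(x)\setminus E|\ge\delta$. By continuity,
$|E\cup B_\rho(x)|=v$ for some $\rho\le r$. The perimeter of this union is at
most $P(E)+C'r^{n-1}$. \qed

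\section{Maximizers of the Energy}

Write $N=X/H$, where $H$ is a normal subgroup of $\Gamma$. Fix $0<v<|N|$ and
$\eps>0$. To a function $f\ge0$ on $X$ we associate
\[
F(x)=\sum_{h\in H}f(hx).
\]
Functions on $X$ that are invariant under $H$, such as $F$, will also be
regarded as functions on $N$. Let $\cA$ be the convex set of measurable $f\ge0$
with
\[
F\le1\ \mbox{ a.e.},\qquad \int_Xf=\int_NF=v .
\]
The constraint on $F$ keeps the density from overlapping itself when it is
projected to $N$. We maximize over $\cA$ the functional
\[
\cE(f)=\frac12B(f)-\frac\eps2\int_Xf^2 .
\]
The second term lets us work with Lipschitz functions, so that no regularity
theory for free boundaries is needed.

Decompose $\Psi=\Psi^+-\Psi^-$ into its positive and negative parts. The
function $\Psi^+$ has bounded support and a logarithmic singularity at $0$, so
$\int_X\Psi^+(d(x,\cdot))$ is bounded uniformly in $x$. The function $\Psi^-$ is
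Lipschitz and nondecreasing. It vanishes when $X$ is compact, and tends to
infinity otherwise. For $f\in\cA$ we have $0\le f\le1$ and
\begin{equation}\label{split}
\cE(f)=\frac12\iint\Psi^+(d)\,f\otimes f+v\int\phi f
-\frac12\iint\Psi^-(d)\,f\otimes f-\frac\eps2\int f^2 .
\end{equation}
The first two terms are bounded on $\cA$. Thus $\cE$ is well defined with values
in $[-\infty,C]$. It is finite on the compactly supported members of $\cA$,
which exist because $v<|N|$.

\begin{lem}\label{exist}
The functional $\cE$ attains its maximum on $\cA$.
\end{lem}

\Pf Let $f_j$ be a maximizing sequence. By (\ref{split}) the integrals
$\iint\Psi^-(d)f_j\otimes f_j$ are bounded. Hence there are points $x_j$ with
\[
\int_X\Psi^-(d(x_j,y))f_j(y)\le C .
\]
Since $H$ is normal, $\Gamma$ preserves $\cA$, and it preserves $\cE$ by Lemma
\ref{kernel}. We may therefore assume that the $x_j$ stay in a compact set. The
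last inequality then shows that the measures $f_j\,dA$ are tight.

Pass to a subsequence converging weakly-$*$ in $L^\infty$ to some $f$. Tightness
gives $\int f=v$. Each finite partial sum of the series defining $F$ is at most
$1$ in the limit, so $f\in\cA$.

The functions $x\mapsto\int\Psi^+(d(x,\cdot))f_j$ are uniformly bounded and
converge pointwise, hence in $L^1_{\rm loc}$. Together with tightness, this
shows that the first term of (\ref{split}) converges to its value at $f$. So
does the second. The same argument on compact subsets of $X\times X$, followed
by exhaustion, shows that $\iint\Psi^-(d)f\otimes f$ is lower semicontinuous
along the sequence. The same is true of $\int f^2$. Thus $f$ is a maximizer.
\qed

From now on $f$ is a maximizer, and
\[
U(x)=\int_XG(x,y)f(y)\,dA(y).
\]
As $\cE(f)$ is finite, $\int\Psi^-(d(x,\cdot))f$ is finite for some $x$. Since
$\Psi^-$ is Lipschitz, it is finite and continuous for all $x$. By (\ref{lap}),
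\begin{equation}\label{poisson}
-\Delta U=f-\frac{\kappa v}{4\pi}
\end{equation}
in the sense of distributions. The right side is bounded, so $U\in C^1(X)$.
Moreover $U$ is bounded above and $\int|U|f<\infty$. If $X$ is not compact, then
$U\to-\infty$ at infinity, because $\Psi^-\to\infty$.

\begin{lem}\label{el}
After a change on a null set, $f$ is Lipschitz with compact support. There are a
number $t$ and an $H$-invariant Lipschitz function $p\ge0$ such that
\[
U=t+\eps f+p\ \mbox{ on }\{f>0\},\qquad F=1\ \mbox{ on }\{p>0\}.
\]
\end{lem}

\Pf For $t\in\mathbb{R}$ let $W=(U-t)_+$. This function has compact support and
is Lipschitz, say with constant $L$. Let $p(x)$ be the least $p\ge0$ such that
\[
\sum_{h\in H}\bigl(W(hx)-p\bigr)_+\le\eps .
\]
The sum has finitely many nonzero terms, and $p$ is $H$-invariant. If $x'$ is at
distance $\rho$ from $x$, then $W(hx')\le W(hx)+L\rho$ for all $h$, and so
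$p(x')\le p(x)+L\rho$. Hence $p$ is Lipschitz. It has compact support as a
function on $N$.

Set $f_t=\eps^{-1}(W-p)_+$. This is Lipschitz with compact support, and its sum
over $H$ is
\[
F_t=\min\Bigl\{1,\ \eps^{-1}\sum_{h\in H}W\circ h\Bigr\}.
\]
By construction $F_t=1$ wherever $p>0$, and
\begin{equation}\label{proj}
U-t-\eps f_t\le p,\qquad\mbox{with equality on }\{f_t>0\}.
\end{equation}
The integral $\int_NF_t$ is continuous in $t$. It vanishes for large $t$, and by
monotone convergence it tends to $|N|$ as $t\to-\infty$. Choose $t$ so that it
equals $v$. Then $f_t\in\cA$, and it remains to show that $f=f_t$.

Differentiating $\cE(f+\theta(f_t-f))$ at $\theta=0^+$ gives
\begin{equation}\label{vi1}
\int_X(U-\eps f)(f_t-f)\le0 .
\end{equation}
On the other hand, by (\ref{proj}),
\[
\int_X(U-t-\eps f_t)f\le\int_NpF\le\int_Np=\int_NpF_t
=\int_X(U-t-\eps f_t)f_t .
\]
Since $f$ and $f_t$ have the same mass, this says that
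$\int(U-\eps f_t)(f-f_t)\le0$. Adding (\ref{vi1}) we get
$\eps\int(f_t-f)^2\le0$. \qed

In particular $F$ is Lipschitz with compact support on $N$. We call the open set
\[
Z=\{x\in X: f(x)>0,\ F(x)<1\}
\]
the transition layer. The next proposition is the main estimate.

\begin{prop}\label{two}
The maximizer satisfies
\begin{equation}\label{first}
\eps\int_X|\nabla f|^2\le v-\frac{\kappa v^2}{4\pi}
\end{equation}
and
\begin{equation}\label{second}
|Z|\le8\pi\eps .
\end{equation}
\end{prop}

\Pf Recall that the gradient of a Lipschitz function vanishes almost everywhere
on each of its level sets. At every point of $N$ either $p=0$ or $F=1$.
Therefore
\[
\int_X\langle\nabla f,\nabla p\rangle=\int_N\langle\nabla F,\nabla p\rangle=0 .
\]
By Lemma \ref{el}, $\nabla U=\eps\nabla f+\nabla p$ a.e.\ on $\{f>0\}$, while
$\nabla f=0$ a.e.\ elsewhere. Testing (\ref{poisson}) with $f$, we find
\[
\eps\int_X|\nabla f|^2=\int_X\langle\nabla f,\nabla U\rangle
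=\int_Xf^2-\frac{\kappa v^2}{4\pi}.
\]
As $f^2\le f$, this proves (\ref{first}).

For (\ref{second}), let $K\subset Z$ be compact. Let $\eta$ be bounded, vanish
outside $K$, and have integral zero. On $K$ we have $f\ge c$ and $F\le1-c$ for
some $c>0$, and each orbit of $H$ meets $K$ in a bounded number of points. Hence
$f+\theta\eta\in\cA$ for all small $\theta$ of either sign. The quadratic
polynomial $\cE(f+\theta\eta)$ has a local maximum at $\theta=0$, so
\begin{equation}\label{stab}
B(\eta)\le\eps\int_X\eta^2 .
\end{equation}

Apply Lemma \ref{hersch} to the restriction of $dA$ to $K\subset S^2$. We obtain
a M\"obius transformation $\Phi=(\Phi_1,\Phi_2,\Phi_3)$ of $S^2$ with
$\int_K\Phi_i=0$. Put $\eta_i=\Phi_i1_K$ and $m_i=\int_K\Phi_i^2$. By
(\ref{dual}) with $\psi=\Phi_i$, and by (\ref{stab}),
\[
m_i^2\le B(\eta_i)\int_{S^2}|\nabla\Phi_i|^2
\le\eps\,m_i\int_{S^2}|\nabla\Phi_i|^2 .
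\]
Since $|\Phi|=1$ and the Dirichlet integral is conformally invariant,
\[
|K|=\sum_im_i\le\eps\int_{S^2}|\nabla\Phi|^2=8\pi\eps .
\]
Exhausting $Z$ by compact sets gives (\ref{second}). \qed

\section{Proof of Theorems}

\noindent{\em Proof of Theorem \ref{main}.} Let $f$ be as in the previous
section. Almost everywhere on $\{F=1\}$ we have $\nabla F=0$, and almost
everywhere on $\{F<1\}$ we have $|\nabla F|\le\sum_h|\nabla f|\circ h$. By the
Cauchy--Schwarz inequality and Proposition \ref{two},
\[
\Bigl(\int_N|\nabla F|\Bigr)^2\le\Bigl(\int_Z|\nabla f|\Bigr)^2
\le|Z|\int_X|\nabla f|^2
\le8\pi\Bigl(v-\frac{\kappa v^2}{4\pi}\Bigr)=2I_\kappa(v)^2 .
\]
Note that $\eps$ has cancelled. By the coarea formula there is $\tau\in(0,1)$
such that the set $E=\{F>\tau\}\subset N$ has
\[
P(E)\le\sqrt2\,I_\kappa(v).
\]
The functions $1_E$ and $F$ differ by at most $1$, and only on $\{0<F<1\}$. This
set is the image of $Z$ in $N$. Hence (\ref{second}) gives
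\[
\bigl|\,|E|-v\,\bigr|\le8\pi\eps .
\]

Now take $\eps$ small and run the construction with $v-8\pi\eps$ in place of
$v$. The resulting set has $v-16\pi\eps\le|E|\le v$. Lemma \ref{ball} yields
\[
I_N(v)\le\sqrt2\,I_\kappa(v-8\pi\eps)+C\sqrt\eps ,
\]
with $C$ independent of $\eps$. Let $\eps\to0$. \qed

Corollary \ref{cor} follows by substituting the value of $\kappa$. For the last
statement of (a), recall that on a closed surface the infimum defining $I(v)$ is
attained by a region bounded by finitely many smooth curves (see \cite{mj}).

\medskip

\noindent{\em Proof of Theorem \ref{conf}.} We repeat the argument with $X=N=M$
and $H$ trivial, so that $F=f$. For $G$ we take the Green function of $M$, which
satisfies $-\Delta G(\cdot,y)=\delta_y-1/V$.

The Green operator is compact on $L^2(M)$, so $\cE$ has a maximizer $f$ on
$\cA$. Its potential solves $-\Delta U=f-v/V$ and is of class $C^1$. Lemma
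\ref{el} and the proofs of (\ref{first}) and (\ref{stab}) do not use the
dimension. They give (\ref{stab}) and
\[
\eps\int_M|\nabla f|^2\le v\Bigl(1-\frac vV\Bigr).
\]
If $\eta$ is bounded with integral zero and $u$ is its potential, then
$B(\eta)=\int|\nabla u|^2$. Hence
$(\int\eta\psi)^2\le B(\eta)\int_M|\nabla\psi|^2$ for smooth $\psi$. This
replaces (\ref{dual}).

Let $K\subset Z$ be compact. The fibers of $\varphi$ are finite, so the image
under $\varphi$ of the volume measure of $K$ has no atoms. By Lemma \ref{hersch}
there is $\sigma$ such that $\Phi=\sigma\circ\varphi$ has $\int_K\Phi=0$. As
before, we obtain $|K|\le\eps\int_M|\nabla\Phi|^2$. Since $\Phi$ is conformal,
$|\nabla\Phi|^2=nJ^{2/n}$, where $J$ is its Jacobian. H\"older's inequality then
gives
\[
|Z|\le\eps\Lambda,\qquad\Lambda=n\,V_c(\varphi)^{2/n}V^{1-2/n}.
\]
Therefore $(\int_M|\nabla f|)^2\le\Lambda v(1-v/V)$, and every set $\{f>\tau\}$
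with $0<\tau<1$ has volume within $\eps\Lambda$ of $v$. The coarea formula and
Lemma \ref{ball} finish the proof of the inequality as above.

Finally, a compact Riemann surface of genus $\gamma$ carries a nonconstant
holomorphic map $\varphi$ to $S^2$ of degree $q\le(\gamma+3)/2$
\cite[Chapter 2]{gh}. For this map $V_c(\varphi)=4\pi q$, and so
$I_M(A/2)^2\le2\pi qA\le\pi(\gamma+3)A$. \qed

\Rk The factor $\sqrt2$ can be traced to (\ref{second}). We test with a map of
$S^2$ onto itself, of energy $8\pi$, because nothing is known about the shape of
the transition layer. Along a round circle the harmonic extension of the
standard parametrization to both sides has energy only $4\pi$, and this is the
value that would give the sharp comparison $I_N\le I_\kappa$.

\end{document}
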